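\documentclass[a4paper]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newtheorem*{convention}{Convention}

\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\B}{\mathcal{B}}

\title{Short Arcs and Monotone Subsequences in Random Meanders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A meander is encoded by the permutation that compares the orders of its intersection points along its two curves. We prove that the length of a typical arc in a uniformly random meander is tight, and that the longest monotone subsequence of its permutation is sublinear. In both cases the exceptional meanders form an exponentially small proportion. This settles two conjectures of Borga, Gwynne, and Sun. The results also hold for singular meanders with an arbitrary weight per tangency, that is, for s-meandric permutations weighted by their tangency polynomials. We deduce that random meanders have subsequential local limits, and that each limit is a single infinite curve passing through all the integers.
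\end{abstract}
\maketitle

\section{Introduction}

A meander is a simple plane curve that crosses a fixed line a given number of times. The enumeration of meanders, proposed by Arnol'd~\cite{Arn88}, is a well-known open problem, for which Di Francesco, Golinelli, and Guitter~\cite{DGG00} predicted an asymptotic formula. Their prediction rests on a description of what a large random meander looks like. Borga, Gwynne, and Sun~\cite{BGS22} made this description into a precise conjecture: the two curves should converge to two independent space-filling $\mathrm{SLE}_8$ curves on a random surface.

Little of this picture has been proved for meanders themselves. If the curve may have many components, then the upper and lower arcs are encoded by independent random walks, and the local limit is known~\cite{CKST19,FT22}. Meanders, however, form an exponentially small part of these systems~\cite{AP05}, and such results do not pass to them. Argunov~\cite{Arg26} recently determined the limiting frequencies of zigzags and, more generally, of submeanders attached to the rest by two arcs. Delecroix, Goujard, Zograf, and Zorich~\cite{DGZZ20} counted meanders with a fixed number of minimal arcs, in which almost all arcs are long. To our knowledge, it has not been excluded that a positive proportion of the arcs of a typical meander have length comparable to its size. Nor has the opposite degeneration been excluded, in which the curve follows the line along a positive proportion of the points.

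Borga, Gwynne, and Sun conjectured that neither happens for a uniformly random closed meander. In their terms:
\begin{enumerate}
\item the cyclic permutation that sends each intersection point to the next one along the curve converges to the identity permuton~\cite[Section~1.3.1]{BGS22};
\item the longest increasing and decreasing subsequences of the meandric permutation are sublinear~\cite[Section~1.5.1]{BGS22}.
\end{enumerate}
They showed that the second statement follows from the conjectured convergence to the meandric permuton, and they gave a heuristic argument for the first. The aim of this paper is to prove both unconditionally and in a stronger form.

We work in the setting of Belousov and Georgievskaia~\cite{BG26}, where the curve may also touch the line. Their \emph{tangency polynomial} $T_\pi(x)$ counts the singular meanders with permutation $\pi$ according to the number of touches. Fix $x\geq0$ and choose $\pi\in S_n$ with probability proportional to $T_\pi(x)$. Thus $x=0$ gives a uniform meandric permutation, and $x=1$ gives the permutation of a uniform singular meander. Our main result (Theorem~\ref{thm:main}) states that for every $\varepsilon>0$ there are $L$ and $c>0$ such that, for all large $n$,
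\begin{align*}
\Pp\bigl(|\pi(i+1)-\pi(i)|\geq L\text{ for at least $\varepsilon n$ indices }i\bigr)&\leq e^{-cn},\\
\Pp\bigl(\pi\text{ has a monotone subsequence of length at least }\varepsilon n\bigr)&\leq e^{-cn}.
\end{align*}
The proof uses no enumeration formula. It has three parts.

\subsection*{Lengths of arcs}
In Section~\ref{sec:tolerant} we introduce \emph{tolerant} measures, under which a bounded surgery changes the probability of a meander by a bounded factor. In Section~\ref{sec:arcs} we prove that arc lengths are tight under such measures (Theorem~\ref{thm:arcs}). A positive density of long arcs forces a positive density of \emph{corridors}, which are long families of nested arcs with little between them. Cutting a corridor leaves a dead end whose tip can be recognized, and no meander has many such tips. The difficulty is to reconnect the line without losing the ability to undo the operation.

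\subsection*{Monotone subsequences}
In Section~\ref{sec:monotone} we show that the cyclic order of any three points on the line can be reversed by a bounded surgery that preserves their order on the curve (Lemma~\ref{lem:reversal}). The surgery is at most $27$-to-one, however far apart the points are. On the other hand, a monotone subsequence of positive density would force almost all triples to have the same orientation. So there is no such subsequence (Theorem~\ref{thm:theta}).

\subsection*{Exponential bounds and infinite meanders}
In Section~\ref{sec:exponential} we show that every family of meanders with the full growth rate has a tolerant measure concentrated near it. This gives exponential bounds (Theorem~\ref{thm:weights}). In Section~\ref{sec:permutations} we deduce the main theorem and the two conjectures (Corollary~\ref{cor:conjectures}), and we construct infinite meanders as subsequential local limits (Theorem~\ref{thm:local}).

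\medskip
Several ideas have precedents. The use of local modifications to create more special points than a configuration can hold goes back to Burton and Keane~\cite{BK89}. Cutting a random surface along a short neck and regluing it is the baby-universe surgery of Jain and Mathur~\cite{JM92}. The case $m=2$ of Lemma~\ref{lem:rearrangement} is essentially the balanced move of Heitsch and Tetali~\cite{HT11}, with the roles of the two curves exchanged. The form of our bounds resembles the sub-ballisticity theorem for self-avoiding walk~\cite{DH13}.

\section{Closed meanders and tolerant measures}\label{sec:tolerant}

Surgeries are easiest to describe for closed non-singular meanders. We return to singular ones in Section~\ref{sec:permutations}.

\begin{definition}
A \emph{closed meander} $M$ consists of a finite nonempty cyclically ordered set, called the \emph{line}, and two noncrossing perfect matchings of this set whose union is a single cycle, called the \emph{curve}. The pairs of the two matchings are the \emph{upper} and \emph{lower arcs}. The number of points, which is also the number of arcs, is denoted by $|M|$. We write $\M_N$ for the set of closed meanders on $\Z/N\Z$, and put $\M=\bigcup_N\M_N$.
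\end{definition}

A \emph{gap} is the space between a point and its successor on the line. The ends of an arc divide the gaps into two sets, and the \emph{length} of the arc is the size of the smaller one.

We write intervals of the line as words. The empty word is allowed, and so is the whole line cut at a gap. An \emph{upper block} is an interval that contains the upper partner of each of its points. Its \emph{height} is the largest number of nested upper arcs in it. An interval is \emph{spanned} by an arc if the arc joins its first and last points.

If the upper arcs are drawn as chords of a disk, they cut it into \emph{upper faces}. These are the vertices of the \emph{upper tree}, whose edges are the upper arcs. The gaps of one upper face cut the line into intervals spanned by upper arcs. Lower blocks and faces are defined in the same way.

\subsection{Surgeries}

\begin{lemma}\label{lem:rearrangement}
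Suppose that the line of a closed meander is $A_1B_1\cdots A_mB_m$, where every $A_iB_i$ is an upper block and every $B_{i-1}A_i$ is a lower block (indices are taken modulo $m$). Then the same arcs form a closed meander on the line $B_mA_m\cdots B_1A_1$.
\end{lemma}

\begin{proof}
The order inside each $A_i$ and $B_i$ is kept, so the words $A_iB_i$ and $B_iA_i$ define the same cyclic order. The new line is a concatenation of the words $B_iA_i$, each of which carries a noncrossing matching by upper arcs. It is also a concatenation of the words $A_iB_{i-1}$, each of which carries a noncrossing matching by lower arcs. The curve is unchanged.
\end{proof}

\begin{example}
Take the upper arcs $12,34,56,78$ and the lower arcs $23,45,67,81$. The decomposition $1\,|\,2\,|\,3\,|\,4\,|\,5\,|\,678$ satisfies the assumptions with $m=3$, and the new line is $67854321$.
\end{example}

\begin{definition}
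To insert a \emph{zigzag} at a point $y$ with upper partner $u$, place new points $y',y''$ immediately after $y$, join them by a lower arc, and replace the upper arc $yu$ by $yy'$ and $y''u$.

Let $X$ be a nonempty upper block, let $p$ be its first point, and let $q$ be the upper partner of $p$. To \emph{wrap} $X$, place new points $r,r'$ immediately after $X$, join them by a lower arc, and replace the upper arc $pq$ by $pr'$ and $qr$. Lower blocks are wrapped symmetrically.
\end{definition}

Both operations produce a closed meander, and they preserve the cyclic orders of the old points on the line and on the curve. A zigzag can be removed if $y$ is known. The wrapped block $Xrr'$ is spanned by the arc $pr'$. Hence \emph{a wrapping can be undone, and $X$ recovered, if either end of the wrapped block is known}.

\begin{remark}\label{rem:completion}
Every nonempty noncrossing perfect matching is the set of lower arcs of a closed meander. Indeed, it is obtained from one arc by repeatedly inserting a matched pair into a gap, and a zigzag has exactly this effect on the lower arcs.
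\end{remark}

\subsection{Tolerant measures}

\begin{definition}
Label the points of each of two closed meanders $M,M'$ by distinct integers. A label used in at least one of them is \emph{exceptional} unless it is used in both and has the same successor, the same upper partner, and the same lower partner in both. The \emph{distance} $\delta(M,M')$ is the least possible number of exceptional labels.

For $\lambda\geq1$, a positive function $w$ on $\M$ is \emph{$\lambda$-tolerant} if
$$
w(M)\leq\lambda^{\delta(M,M')}w(M')\qquad\text{for all }M,M'\in\M.
$$
A \emph{$\lambda$-tolerant measure} is a probability measure on $\M$ whose mass function has this property.
\end{definition}

The function $\delta$ is a Hamming distance minimized over relabelings, so it satisfies the triangle inequality. Also, $\bigl||M|-|M'|\bigr|\leq\delta(M,M')$. Zigzags, wrappings, and rearrangements with $m\leq3$ move a meander by a bounded distance. Isomorphic meanders are at distance zero, so a tolerant measure is invariant under rotations of the line.

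\begin{convention}
In Sections~\ref{sec:tolerant}--\ref{sec:monotone}, $\Pp$ is a $\lambda$-tolerant measure and $C$ denotes constants depending only on $\lambda$. The \emph{density} of a nonnegative function $f$ on $\M$ is
$$
\langle f\rangle=\E\bigl[f(M)/|M|\bigr].
$$
The density of a family of objects is the density of their number.
\end{convention}

A \emph{marked meander} is a closed meander with a distinguished point or gap, and possibly further data.

\begin{lemma}\label{lem:mass}
Suppose that isomorphism classes of marked meanders send nonnegative masses to one another, and that mass is sent only between meanders at distance at most $s$. Let $f_{\mathrm{out}}(M)$ and $f_{\mathrm{in}}(M)$ be the sums, over all markings of $M$, of the masses sent and received by the corresponding classes. Then
$$
\langle f_{\mathrm{out}}\rangle\leq\lambda^s\langle f_{\mathrm{in}}\rangle.
$$
\end{lemma}

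\begin{proof}
Rotations act freely on marked meanders, so each class with $N$ points has exactly $N$ representatives on $\Z/N\Z$. Thus $\langle f_{\mathrm{out}}\rangle$ is the sum, over all transfers, of the mass times $\Pp(M)$, where $M$ underlies the sender. Similarly, $\langle f_{\mathrm{in}}\rangle$ is the same sum with $\Pp(M')$, where $M'$ underlies the receiver. It remains to use $\Pp(M)\leq\lambda^s\Pp(M')$.
\end{proof}

For a gap $g$, let $\deg g$ be the number of gaps on its lower face. Equivalently, $\deg g$ is the number of nonempty lower blocks that begin at $g$.

\begin{lemma}\label{lem:faces}
The density of gaps with $\deg g>d$ is at most $C/d$.
\end{lemma}

\begin{proof}
Wrap a nonempty lower block and mark its first point. This map is injective, so Lemma~\ref{lem:mass} gives $\langle\sum_g\deg g\rangle\leq C$.
\end{proof}

\section{Corridors and short arcs}\label{sec:arcs}

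\begin{theorem}\label{thm:arcs}
For every $\lambda\geq1$ and $\varepsilon>0$ there is $L$ such that, under every $\lambda$-tolerant measure, the density of arcs of length at least $L$ is at most $\varepsilon$.
\end{theorem}

\subsection{Corridors and tips}

\begin{definition}\label{def:corridor}
Let $K,W$ be positive integers. Let $X=X_0$ be an upper block such that the points immediately before and after it are the two ends of an upper arc. We call $X$ a \emph{$(K,W)$-corridor} if there are decompositions
$$
X_{j-1}=P_j\,p_j\,X_j\,q_j\,Q_j,\qquad 1\leq j\leq W,
$$
in which $p_jq_j$ is an upper arc, the words $P_j,X_j,Q_j$ are upper blocks, and
\begin{enumerate}
\item $|X_0|-|X_j|\leq Kj$;
\item the heights of $P_j$ and $Q_j$ are at most $K+j/2$.
\end{enumerate}
The \emph{width} of $X$ is the number of lower arcs joining $X$ to its complement.
\end{definition}

At most one corridor begins at a given gap. The width is even, and it is positive because the curve is connected.

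For a point $p$ of a closed meander, consider the interval that runs forward from $p$ to its upper partner. Let $\tau(p)$ be the first gap inside this interval that is covered by the largest number of upper arcs of the interval. For a gap $t$, let $\nu_h(t)$ be the number of points $p$ for which $\tau(p)$ is within distance $h$ of $t$ on the line. Clearly,
\begin{equation}\label{eq:tips}
\sum_t\nu_h(t)\leq(2h+1)|M|.
\end{equation}
The next lemma says that joining the two ends of a corridor creates a gap with a large value of $\nu_h$. Put $H=K(2K+2)$.

\begin{lemma}\label{lem:tip}
Let $X$ be a $(K,W)$-corridor and let $1\leq j\leq W$. Suppose that another closed meander contains the interval
$$
q_jQ_j\cdots q_1Q_1\;E\;P_1p_1\cdots P_jp_j,
$$
where $E$ is an upper block and the other points have the same upper partners as in $X$. Then the gap $t$ immediately before $P_1p_1$ satisfies $\nu_{H+|E|}(t)\geq j$.
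\end{lemma}

\begin{proof}
Fix $i\leq j$ and consider the interval from $q_i$ to $p_i$. In it, $t$ is covered by $i$ upper arcs. For $2\leq l\leq i$, a gap between $q_l$ and $q_{l-1}$, or between $p_{l-1}$ and $p_l$, is covered by at most
$$
(i-l+1)+K+l/2
$$
upper arcs. This is less than $i$ if $l>2K+2$. Therefore $\tau(q_i)$ lies between $q_l$ and $p_l$ for $l=\min(i,2K+2)$. That interval contains $t$ and has at most $H+|E|$ points. So each of $q_1,\dots,q_j$ is counted by $\nu_{H+|E|}(t)$.
\end{proof}

\subsection{Wide corridors}
A wide corridor can be cut and reattached in many ways, and~\eqref{eq:tips} limits the total number of these ways.

\begin{lemma}\label{lem:wide}
For all positive integers $k,d$, the density of $(K,W)$-corridors of width greater than $k$ is at most
$$
\frac Cd+\frac{Cd(2H+2)}{k}\left(2K+\frac{2^{k+1}}{W}\right).
$$
\end{lemma}

\begin{proof}
Let $X$ be such a corridor in $M$. Write the line as $XY$, and let $g$ be the gap before $X$. By Lemma~\ref{lem:faces}, the first term accounts for the corridors with $\deg g>d$. Assume that $\deg g\leq d$.

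\textbf{The surgery.} Call a prefix of $X$ \emph{free} if no lower arc joins it to the rest of $X$. A prefix whose last point has its lower partner in $Y$ is free, since lower arcs do not cross. Hence there are at least $k$ nonempty proper free prefixes. Let $A$ be any of the $k$ shortest ones, and write $X=AB$.

Write $Y=A'B'$, where $B'$ is the shortest suffix containing all points of $Y$ whose lower partners lie in $A$. Then $B'A$ is a lower block. This is clear if $B'$ is empty. Otherwise, the lower arc at the first point of $B'$ ends in $A$ and spans a lower block, and the remaining points of $A$ can only be matched with one another. The complementary interval $BA'$ is also a lower block.

By Lemma~\ref{lem:rearrangement}, the same arcs form a closed meander on the line $B'A'BA$. Wrap its upper block $B'A'$ and call the result $M'$. Let $t$ be the gap of $M'$ between $B$ and $A$. For each of the $k$ choices of $A$, we send mass $1$ from $(M,X)$ to $(M',t)$.

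\textbf{Undoing the surgery.} Suppose that we know $(M',t)$ and also one of the intervals $A,B$. Then we know one end of the wrapped block. So we can unwrap it and find $A$, $B$, and $B'A'$. It remains to find the end of the lower block $AB'$, which begins at $t$.

Every nonempty lower block that is a prefix of $AB'$ is either a prefix of $A$, or the complement in $AB'$ of a lower block that is a suffix of $B'$. In $M$, these prefixes of $A$ and suffixes of $B'$ run between $g$ and distinct gaps of the lower face of $g$. There are therefore at most $d$ of them, and $AB'$ is one of the $d$ shortest nonempty lower blocks beginning at $t$. Thus at most $d$ triples $(M,X,A)$ are compatible with our data.

\textbf{The mass received.} Put $a=\min(|A|,|B|)$ and $j=\min(W,\lfloor a/K\rfloor)$. By condition~(1) of Definition~\ref{def:corridor}, $A$ begins with $P_1p_1\cdots P_jp_j$ and $B$ ends with $q_jQ_j\cdots q_1Q_1$. The upper arcs of $X$ were not changed. Hence, in $M'$, Lemma~\ref{lem:tip} gives
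$$
\nu_H(t)\geq\min(W,\lfloor a/K\rfloor).
$$

If $a<KW$, then $a<K(\nu_H(t)+1)$. Specifying $a$, and which of $A,B$ has this length, we see that $(M',t)$ receives at most $2dK(\nu_H(t)+1)$ from such triples.

If $a\geq KW$, then $\nu_H(t)\geq W$. Each free prefix is obtained from the preceding one by adding either the next point, or the interval from the next point to its lower partner. The lower arcs of the old points are the same in $M'$. So, starting from $t$, there are at most $2^{k+1}$ possibilities for $A$, and $(M',t)$ receives at most $2^{k+1}d\,\nu_H(t)/W$ from such triples.

By~\eqref{eq:tips}, the total mass received by the gaps of $M'$ is at most
$$
d(2H+2)\bigl(2K+2^{k+1}/W\bigr)|M'|.
$$
Every corridor under consideration sends mass $k$, and $\delta(M,M')$ is bounded by an absolute constant. Lemma~\ref{lem:mass} completes the proof.
\end{proof}

\subsection{Narrow corridors}
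A narrow corridor can be detached as a separate meander and then reattached by any of its gaps.

\begin{lemma}\label{lem:narrow}
The density of $(K,W)$-corridors of width at most $k$ is at most $C^k(2H+2k+1)/W$.
\end{lemma}

\begin{proof}
Write the line of $M$ as $XY$, where $X$ is a corridor of width $\kappa\leq k$. Let $u_1,\dots,u_\kappa$ be the points of $X$ with lower partners in $Y$, listed in order. No lower arc inside $X$ covers any of them. Append to $X$ a word $E=e_\kappa\cdots e_1$ of new points, and join $u_i$ to $e_i$ by a lower arc.

The arcs on $XE$ form disjoint paths with ends in $E$. There is no cycle, since the curve of $M$ is connected. When drawn in the plane, the paths avoid the half-strip above $E$, so they pair the points of $E$ in a noncrossing way. By Remark~\ref{rem:completion}, there are noncrossing upper arcs on $E$ that join the paths into one cycle. Choose them by a fixed rule. We obtain a closed meander $M_X$ on the line $XE$. By Lemma~\ref{lem:tip}, its gap $t$ before $X$ satisfies
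\begin{equation}\label{eq:narrow tip}
\nu_{H+k}(t)\geq W.
\end{equation}
In the same way, complete $Y$ to a closed meander $M_Y$ on the line $V=YE'$.

Cut the line of $M_X$ at any gap to obtain a word $U$. Let $a$ be the last point of $U$, let $b$ be the first point of $V$, and let $a^*,b^*$ be their lower partners. On the line $UV$, replace the lower arcs $a^*a$ and $bb^*$ by $ab$ and $a^*b^*$. This standard splice joins the two curves into one and creates no crossing. Wrap the upper block $V$ and call the result $M'$. Then $\delta(M,M')=O(k)$. For each of the $|M_X|$ choices of $U$, send mass $1/|M_X|$ from $(M,X)$ to $(M',b)$.

Given $(M',b)$, we can unwrap $V$ and undo the splice. This recovers $M_X$ and $M_Y$, together with the words $U$ and $V$. If we also know $\kappa$ and $t$, we can delete $E$ and $E'$ and rejoin the loose ends of $X$ to those of $Y$ in the unique noncrossing way. This recovers $(M,X)$. By~\eqref{eq:tips}, at most $(2H+2k+1)|M_X|/W$ gaps of $M_X$ satisfy~\eqref{eq:narrow tip}. Hence $(M',b)$ receives at most $k(2H+2k+1)/W$. Every corridor sends mass $1$, so the result follows from Lemma~\ref{lem:mass}.
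\end{proof}

\begin{corollary}\label{cor:corridors}
For fixed $\lambda$ and $K$, the density of $(K,W)$-corridors tends to zero as $W\to\infty$, uniformly over $\lambda$-tolerant measures.
\end{corollary}

\begin{proof}
Add the bounds of Lemmas~\ref{lem:wide} and~\ref{lem:narrow}. Let $W$, then $k$, and then $d$ tend to infinity.
\end{proof}

\subsection{From long arcs to corridors}
We use an elementary maximal inequality. If $b_1,\dots,b_r\geq0$ and $\beta>0$, then
\begin{equation}\label{eq:maximal}
\#\{0\leq i<r\mid b_{i+1}+\dots+b_{i+j}>\beta j\text{ for some }1\leq j\leq r-i\}\leq\frac1\beta\sum_{l=1}^r b_l.
\end{equation}
To see this, take the least such $i$ and a corresponding $j$, discard the indices $i,\dots,i+j-1$, and repeat. The sums used in different steps have no common terms.

\begin{proof}[Proof of Theorem~\ref{thm:arcs}]
Exchanging upper and lower arcs preserves tolerance, so it suffices to consider upper arcs. Let $a_L(M)$ be the number of upper arcs of length at least $L$. Suppose that the theorem fails. By a diagonal argument, there is a sequence of $\lambda$-tolerant measures along which $\langle a_L\rangle\to\rho_L$ for every $L$, where $\rho_L$ decreases to a limit $\rho>0$. Choose $J$ with $\rho_J\leq9\rho/8$, and an integer $K\geq\max(J,8/\rho)$. Let $W$ be arbitrary, and take $L\geq\max(J,16W/\rho)$.

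In a meander with $N$ points, the upper arcs of length at least $L$ form a subtree $T$ of the upper tree, because an arc that separates two of them also has length at least $L$. Beyond the last edge leading to each leaf of $T$ there are at least $L$ gaps, and these sets of gaps are disjoint. Thus $T$ has at most $N/L$ leaves. It therefore splits into at most $2N/L$ paths whose interior vertices have degree two in $T$. Direct each path arbitrarily, and associate with each edge the interval of points strictly on its forward side.

At an interior vertex $F$ of a path, the interval of the incoming edge has the form $PpX'qQ$. Here $pq$ is the outgoing edge, $X'$ is its interval, and $P,Q$ are upper blocks containing no edge of $T$. Put $m(F)=|P|+|Q|+2$, and let $h(F)$ be the larger of the heights of $P$ and $Q$. Then
$$
\sum_Fm(F)\leq N,\qquad\sum_F\max\bigl(h(F)-J,0\bigr)\leq a_J-a_L.
$$
Indeed, the sets $P\cup Q\cup\{p,q\}$ for different $F$ are disjoint. Moreover, among $h(F)$ nested arcs of $P$ or $Q$, all but the innermost $J$ have length at least $J$, and none belongs to $T$.

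At most $2WN/L$ edges are followed by fewer than $W$ edges on their path. By~\eqref{eq:maximal} with $\beta=K$, condition~(1) of Definition~\ref{def:corridor} fails for at most $N/K$ of the other edges. By~\eqref{eq:maximal} with $\beta=1/2$, condition~(2) fails for at most $2(a_J-a_L)$ of them. The intervals of all remaining edges are distinct $(K,W)$-corridors. Along our sequence of measures, the lower limit of the density of corridors is therefore at least
$$
\rho_L-\frac{2W}{L}-\frac1K-2(\rho_J-\rho_L)\geq\frac\rho2.
$$
Since $K$ does not depend on $W$, this contradicts Corollary~\ref{cor:corridors}.
\end{proof}

\section{Reversal of triples and monotone subsequences}\label{sec:monotone}

\subsection{Reversal lemma}

\begin{lemma}\label{lem:reversal}
There is a map $(M,y_1,y_2,y_3)\mapsto(M',y_1,y_2,y_3)$ on isomorphism classes of closed meanders with three distinct marked points that has the following properties.
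\begin{enumerate}
\item The marked points have opposite cyclic orders on the lines of $M$ and $M'$.
\item The curve of $M'$ is obtained from that of $M$ by inserting at most $18$ points.
\item Apart from these points, the line of $M'$ is obtained by cutting the line of $M$ into at most six intervals and permuting them. The distance $\delta(M,M')$ is bounded by an absolute constant.
\item The map is at most $27$-to-one.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $y_1,y_2,y_3$ occur on the line in this cyclic order. The other case is symmetric, and by~(1) the two cases have disjoint images. Indices are taken modulo $3$.

\textbf{The construction.} Insert a zigzag at each $y_i$ in turn. The three upper arcs $y_iy_i'$ cut off three leaves of the upper tree. Some upper face separates these leaves from one another. Cutting at three of its gaps, we write the line as $X_1X_2X_3$, where $X_i$ is an upper block containing $y_i$.

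Write $X_i=A_iB_i$, where $A_i$ is the shortest prefix containing all points of $X_i$ whose lower partners lie in $X_{i-1}$. If $A_i$ is nonempty, the lower arc at its last point spans a lower block that contains $A_i$ and lies in $X_{i-1}A_i$. Thus, for every $i$, no lower arc joins $A_i$ to $B_i$ or to $X_{i+1}$. By definition, none joins $B_i$ to $X_{i-1}$. So every lower arc has both ends in one of the intervals $B_{i-1}A_i$, and these intervals are lower blocks.

By Lemma~\ref{lem:rearrangement}, we obtain a closed meander on the line
$$
U_3U_2U_1,\qquad U_i=B_iA_i.
$$
Wrap each nonempty lower block $A_iB_{i-1}$, and regard the two new points as the end of $B_{i-1}$. They are joined by an upper arc, so each $U_i$ remains an upper block. Finally, wrap $U_1$, $U_2$, and $U_3$. The result $M'$ has properties (1)--(3).

\textbf{Undoing the construction.} The three arcs spanning the wrapped blocks $U_i$ bound an upper face whose gaps separate the marked points from one another. No other upper face has this property, since all gaps of any other face lie inside one of these three blocks. Hence $(M',y_1,y_2,y_3)$ determines the three blocks, and we can unwrap them.

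We next locate the prefix $B_{i-1}$ of $U_{i-1}$. If $A_i$ is nonempty, then $B_{i-1}$ ends at the last point of $U_{i-1}$ whose lower partner lies in $U_i$. If $A_i$ is empty, then $B_{i-1}$ is either empty or spanned by a lower arc. So there are at most three possibilities for each $i$. Once they are chosen, we can undo the lower wrappings, the rearrangement, and the zigzags. This proves~(4).
\end{proof}

\subsection{Stationary limits}
Choose $M\in\M$ according to $\Pp$, and direct its curve by a fair coin. Let $v_j$, $j\in\Z$, be the successive points of the curve, with $v_0=0$. Let $\sigma_M(j)$ be the representative of $v_j$ in $(-|M|/2,|M|/2]$. Moving the origin to $v_1$ preserves the law of the directed meander, since the origin is uniform given the isomorphism class.

Consider a sequence of $\lambda$-tolerant measures under which $|M|\to\infty$ in probability. By Theorem~\ref{thm:arcs}, each $\sigma_M(j)$ is tight. Hence $\sigma_M$ has subsequential limits in law in $\Z^\Z$. Every such limit $\sigma$ is injective, satisfies $\sigma(0)=0$, and has stationary increments.

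Let $\Lambda_r$ be the length of a longest increasing subsequence of $\sigma(0),\dots,\sigma(r-1)$. It is a function of the increments, and $0\leq\Lambda_r\leq r$. Also $\Lambda_{r+s}\leq\Lambda_r+\Lambda_s\circ\mathsf S^r$, where $\mathsf S$ shifts the increments. Kingman's subadditive ergodic theorem~\cite{Kin68} states that, under these conditions, $\Lambda_r/r$ converges almost surely and in $L^1$ to a shift-invariant random variable. We denote it by $\theta$.

\begin{lemma}\label{lem:alignment}
For every $a>0$,
$$
\lim_{L\to\infty}\frac1L\sum_{j=1}^L\Pp\bigl(\sigma(j)<0,\ \theta\geq a\bigr)=0.
$$
\end{lemma}

\begin{proof}
Conditioning on an invariant event preserves stationarity, so we may assume that $\theta\geq a$ almost surely. Fix $\eta>0$. Choose $r$ such that $\E|\Lambda_s/s-\theta|\leq a\eta$ for all $s\geq r$. Then choose an integer $D$ such that $\{\sigma(0),\dots,\sigma(r-1)\}$ has diameter greater than $D$ with probability at most $\eta$.

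Divide $\{0,\dots,qr-1\}$ into $q$ consecutive segments of length $r$. Let $\Lambda^{(b)}$ be the length of a longest increasing subsequence in the $b$th segment. Choose a longest increasing subsequence $I$ of the whole sequence, and let $u$ be the number of segments that it misses. Then
$$
\Lambda_{qr}\leq(q-u)\theta r+\sum_{b=1}^q\bigl|\Lambda^{(b)}-\theta r\bigr|.
$$
Since $\theta\geq a$, this gives $\E u\leq2\eta q$.

Call a segment \emph{good} if it meets $I$ and its image under $\sigma$ has diameter at most $D$. The expected number of other segments is at most $3\eta q$. If two good segments have at least $2D$ good segments between them, the values along $I$ rise by more than $2D$ from the first to the second. All values in the first segment are then smaller than all values in the second. Counting inversions, we obtain
$$
\sum_{j=1}^{qr}(qr-j)\,\Pp\bigl(\sigma(j)<0\bigr)\leq r^2\bigl(3\eta q^2+(2D+1)q\bigr).
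$$
Taking $q=\lceil2L/r\rceil$ shows that the upper limit of the average in the statement is at most $12\eta$.
\end{proof}

\begin{definition}
A set of points of a closed meander with a directed curve is \emph{aligned} if the line and the curve induce the same cyclic order on it. We denote by $\Lambda_r^\circ$ the largest size of an aligned subset of $\{v_0,\dots,v_{r-1}\}$.
\end{definition}

If $|M|\geq r$, such a subset is aligned exactly when its values under $\sigma_M$ form a cyclic shift of an increasing sequence. We use this description to define $\Lambda_r^\circ$ for the limit $\sigma$ as well. Then
\begin{equation}\label{eq:cyclic}
\Lambda_r\leq\Lambda_r^\circ\leq2\Lambda_r.
\end{equation}

\begin{theorem}\label{thm:theta}
For every limit $\sigma$ as above, $\theta=0$ almost surely.
\end{theorem}

\begin{proof}
For $0<i<j$, let $G^+_{ij}$ be the event that $v_0,v_i,v_j$ are distinct and occur on the line in this cyclic order. Let $G^-_{ij}$ be the event that they are distinct and occur in the opposite order. In the limit, these events are read from $\sigma(0),\sigma(i),\sigma(j)$.

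Fix $a>0$ and positive integers $r,L$. On $G^+_{ij}$, apply Lemma~\ref{lem:reversal} to $v_0,v_i,v_j$, keeping the direction of the curve. Positions along the curve increase by at most $18$. At least one sixth of any aligned set lies in one of the six intervals, and this part remains aligned. Hence, for each of our tolerant measures, Lemma~\ref{lem:mass} and rotation invariance give
$$
\sum_{0<i<j<L}\Pp\bigl(G^+_{ij},\ \Lambda^\circ_r\geq ar,\ |M|>r+L\bigr)
\leq C\sum_{0<i<j<L+18}\Pp\bigl(G^-_{ij},\ \Lambda^\circ_{r+18}\geq ar/6\bigr).
$$
The constant $C$ does not depend on $r$ or $L$. Pass to the limit $\sigma$, and then let $r\to\infty$ using~\eqref{eq:cyclic}. We obtain
\begin{equation}\label{eq:triples}
\sum_{0<i<j<L}\Pp\bigl(G^+_{ij},\ \theta>a\bigr)\leq C\sum_{0<i<j<L+18}\Pp\bigl(G^-_{ij},\ \theta\geq a/12\bigr).
\end{equation}

On $G^-_{ij}$ we have $\sigma(i)<0$ or $\sigma(j)<\sigma(i)$. By stationarity and Lemma~\ref{lem:alignment}, the sum on the right of~\eqref{eq:triples} is $o(L^2)$, and therefore so is the sum on the left. Exactly one of $G^+_{ij}$ and $G^-_{ij}$ occurs, so adding the two sums gives
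$$
\binom{L-1}{2}\Pp(\theta>a)=o(L^2).
$$
Thus $\Pp(\theta>a)=0$ for every $a>0$.
\end{proof}

\section{Exponential bounds}\label{sec:exponential}

\begin{definition}
A function $w$ on $\M$ is an \emph{admissible weight} if it is $\lambda$-tolerant for some $\lambda$ and $w(\M_N)=O(N)$. Here $w(\B)=\sum_{M\in\B}w(M)$.
\end{definition}

\begin{lemma}\label{lem:tilt}
Let $w$ be admissible. Let $\B_m\subseteq\M_{N_m}$, where $N_m\to\infty$ and $w(\B_m)\geq e^{-o(N_m)}$. Then there are measures $\Pp_m$, all tolerant with the same constant, under which $\delta(M,\B_m)/N_m\to0$ in probability.
\end{lemma}

\begin{proof}
Let $\Pp_m(M)$ be proportional to $w(M)2^{-\delta(M,\B_m)}$. This function is $2\lambda$-tolerant by the triangle inequality. A meander at distance $s$ from $\B_m$ has between $N_m-s$ and $N_m+s$ points. Before normalization, all such meanders together have mass
$$
O\bigl((2s+1)(N_m+s)2^{-s}\bigr).
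$$
So the total mass is finite, and for each $\eta>0$ the contribution of $s\geq\eta N_m$ is exponentially small in $N_m$. The total mass is at least $w(\B_m)$, and the lemma follows.
\end{proof}

\begin{theorem}\label{thm:weights}
Let $w$ be admissible and let $\varepsilon>0$. There are $L$ and $c>0$ such that, for all large $N$, each of the following subsets of $\M_N$ has weight at most $e^{-cN}$:
\begin{enumerate}
\item the meanders with at least $\varepsilon N$ arcs of length at least $L$;
\item the meanders that have an aligned set of at least $\varepsilon N$ points for one of the two directions of the curve.
\end{enumerate}
\end{theorem}

\begin{proof}
\textbf{Long arcs.} Suppose that the first bound fails. Then there are $N_m\to\infty$ and sets $\B_m\subseteq\M_{N_m}$ of weight at least $e^{-N_m/m}$ whose elements have at least $\varepsilon N_m$ arcs of length at least $m$. Take the measures of Lemma~\ref{lem:tilt}. Given $M$, let $M_0$ be a nearest element of $\B_m$, labeled so that there are $s=\delta(M,M_0)$ exceptional points. In probability, $s/N_m\to0$ and $|M|/N_m\to1$.

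Fix $L$ and let $m\geq L$. An arc of $M$ of length less than $L$ is also such an arc of $M_0$, unless the short interval it spans contains an exceptional point. This excludes at most $2Ls$ arcs. So $M$ has at most $(1-\varepsilon)N_m+2Ls$ arcs of length less than $L$. For every $L$, the density of arcs of length at least $L$ is therefore at least $\varepsilon-o(1)$. This contradicts Theorem~\ref{thm:arcs}.

\textbf{Aligned sets.} Suppose that the second bound fails. Define $\B_m$, the measures, $M_0$, and $s$ in the same way, using meanders with an aligned set of size at least $\varepsilon N_m$. Pass to a subsequence along which $\sigma_M$ converges to a limit $\sigma$.

Fix $r\geq2$. A \emph{window} is a sequence of $r$ consecutive points of the curve, read in either direction. Its \emph{score} is the largest size of an aligned subset for that direction. The $2N_m$ windows of $M_0$ have total score at least $\varepsilon rN_m$, since each point of an aligned set lies in $r$ windows of the corresponding direction.

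Call a window of $M$ \emph{safe} if it stays within distance $D$ of its first point on the line, and no exceptional point lies within this distance. A safe window is a window of $M_0$ with the same score. If $u$ windows of $M$ are unsafe, then all but at most $u+2s$ windows of $M_0$ arise in this way. Hence the average score in $M$ is at least
$$
\frac{r(\varepsilon N_m-u-2s)}{2|M|}.
$$
Exceptional points make at most $2(2D+1)s$ windows unsafe. By Theorem~\ref{thm:arcs}, the density of the other unsafe windows tends to zero as $D\to\infty$, uniformly in $m$. Letting $m\to\infty$ and then $D\to\infty$, we find that $\E\Lambda_r^\circ\geq\varepsilon r/2$ for $\sigma$. By~\eqref{eq:cyclic}, $\E\theta\geq\varepsilon/4$, which contradicts Theorem~\ref{thm:theta}.
\end{proof}

\section{Random meandric and s-meandric permutations}\label{sec:permutations}

We recall the model of~\cite{BG26}. A \emph{singular meander} $S$ of order $n$ is a simple plane path from $0$ to $n+1$ that consists of $n+1$ semicircles with diameters on the real axis, visits each of the points $1,\dots,n$ once, and starts in the upper half-plane. Its permutation $\pi\in S_n$ lists these points in the order of the visits. A point is a \emph{touch} if its two semicircles lie on the same side of the axis, and $\operatorname{t}(S)$ is the number of touches. The tangency polynomial $T_\pi(x)$ is the sum of $x^{\operatorname{t}(S)}$ over all $S$ with permutation $\pi$, where $0^0=1$. We use two identities from~\cite[Theorems~7 and~8]{BG26}:
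\begin{equation}\label{eq:identities}
T_{\pi^{-1}}(x)=T_\pi(x),\qquad T_{\pi\oplus\pi'}(x)=T_\pi(x)T_{\pi'}(x),
\end{equation}
where $\oplus$ is the direct sum of permutations.

\begin{convention}
We fix $x\geq0$ and choose a singular meander $S$ of order $n$ with probability $x^{\operatorname{t}(S)}/Z_n$, where $Z_n=\sum_{\pi\in S_n}T_\pi(x)$. Its permutation is denoted by $\pi_n$.
\end{convention}

\subsection{Main theorem}

\begin{theorem}\label{thm:main}
For every $x\geq0$ and $\varepsilon>0$ there are $L$ and $c>0$ such that, for all large $n$, each of the following events has probability at most $e^{-cn}$:
\begin{enumerate}
\item $|\pi_n(i+1)-\pi_n(i)|\geq L$ for at least $\varepsilon n$ indices $i$;
\item $\pi_n$ has an increasing or decreasing subsequence of length at least $\varepsilon n$.
\end{enumerate}
\end{theorem}

\begin{proof}
\textbf{Resolving the touches.} Call an arc of length one a \emph{cup}. Let $M\in\M_N$, and let $\Gamma$ be a set of disjoint cups that avoid the point $0$. Contract each cup of $\Gamma$ to a point. Split $0$ into an initial point, which keeps the upper arc, and a terminal point, which keeps the lower arc. We obtain a singular meander of order $N-1-|\Gamma|$ with $|\Gamma|$ touches, whose last semicircle lies below the axis.

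Every singular meander with this last property arises from exactly one pair $(M,\Gamma)$. Indeed, there is exactly one way to separate the two semicircles at a touch so that they do not cross, and their ends are then joined by a cup on the other side. If the last semicircle of $S$ lies above the axis, we first extend $S$ by a lower semicircle from $n+1$ to $n+2$. Altogether, for each $n$ we get an injection $S\mapsto(M,\Gamma)$ with
\begin{equation}\label{eq:resolution}
|\Gamma|=\operatorname{t}(S),\qquad |M|-|\Gamma|\in\{n+1,n+2\},\qquad n<|M|\leq2n+2.
\end{equation}

In particular, $Z_n$ grows at most exponentially. Also $Z_n\geq1$, and $Z_{n+m}\geq Z_nZ_m$ by~\eqref{eq:identities}. By Fekete's lemma there is $z\in(0,1]$ such that
$$
e^{-o(n)}\leq z^nZ_n\leq1.
$$

\textbf{The weight.} Define
$$
w(M)=z^{|M|}\sum_\Gamma(x/z)^{|\Gamma|},
$$
where $\Gamma$ runs over all sets of disjoint cups of $M$. Forbidding one cup decreases the sum by a factor of at most $1+x/z$. When two meanders are compared, every cup without exceptional ends belongs to both. Hence $w$ is tolerant with $\lambda=z^{-1}(1+x/z)^2$. Forbidding the cups at $0$ and using the correspondence above, we get
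$$
w(\M_N)\leq(1+x/z)^2\sum_{1\leq n<N}z^{n+1}Z_n=O(N).
$$
So $w$ is admissible.

\textbf{The estimate.} Take $L$ and $c'$ from Theorem~\ref{thm:weights}, applied with $\varepsilon/4$. Resolving touches does not decrease the distance between the ends of a semicircle. After the line is closed up, at most $2L$ arcs have length less than $L$ by way of the point $0$. Thus, in case~(1), $M$ has at least $\varepsilon n-2L$ arcs of length at least $L$. In case~(2), $M$ has an aligned set of at least $\varepsilon n$ points for one direction of its curve. For large $n$, both numbers exceed $\varepsilon|M|/4$. By~\eqref{eq:resolution}, each event has probability at most
$$
\frac{1}{z^{n+2}Z_n}\sum_{N>n}e^{-c'N}\leq e^{-c'n+o(n)}.\qedhere
$$
\end{proof}

Number the points of a closed meander by $1,\dots,2n$ along the line, and follow the curve from the point $1$, starting with the lower arc. In~\cite{BGS22}, the \emph{meandric permutation} sends each point to the time of its visit, and the \emph{cyclic meandric permutation} $\gamma_n$ sends each point to the next point visited. Convergence to the identity permuton means that the uniform measure on the points $(j/2n,\gamma_n(j)/2n)$ converges weakly to the uniform measure on the diagonal of $[0,1]^2$.

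\begin{corollary}\label{cor:conjectures}
Both conjectures of Borga, Gwynne, and Sun stated in the introduction hold. For a uniformly random closed meander with $2n$ points, the cyclic meandric permutation converges in probability to the identity permuton. The lengths of the longest increasing and decreasing subsequences of the meandric permutation, divided by $n$, converge in probability to zero.
\end{corollary}

\begin{proof}
For $x=0$, the correspondence in the preceding proof identifies closed meanders with $2n$ points and non-singular meanders of order $2n-1$. Reflection in the axis exchanges the two conventions for the first arc. By Theorem~\ref{thm:main}(1), with probability tending to one, $|\gamma_n(j)-j|<L$ for all but $2\varepsilon n+2$ points $j$. Since $\varepsilon$ is arbitrary, the first statement follows. After deletion of its fixed point $1$, the meandric permutation has the law of $\pi_{2n-1}^{-1}$. Inversion preserves the lengths of monotone subsequences, so Theorem~\ref{thm:main}(2) gives the second statement.
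\end{proof}

\subsection{Infinite meanders}
Choose $i_n$ uniformly from $\{1,\dots,n\}$, independently of $S$, and put
$$
\sigma_n(j)=\pi_n(i_n+j)-\pi_n(i_n).
$$
Let $\xi_n(j)\in\{+,-\}$ be the side of the semicircle that leaves $\pi_n(i_n+j)$. If $i_n+j\notin\{1,\dots,n\}$, put $\sigma_n(j)=0$ and $\xi_n(j)=+$. The pair $(\sigma_n,\xi_n)$ describes $S$ as seen from a random intersection point.

\begin{theorem}\label{thm:local}
For every $x\geq0$, the sequence $(\sigma_n,\xi_n)$ is tight in $(\Z\times\{+,-\})^\Z$. In every subsequential limit $(\sigma,\xi)$, the map $\sigma$ is almost surely a bijection of $\Z$. The semicircles joining $\sigma(j)$ to $\sigma(j+1)$ on the side $\xi(j)$ form a single curve without self-intersections that passes through every integer.
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:main}(1), every increment $\sigma_n(j+1)-\sigma_n(j)$ is tight. This proves tightness in the product topology. Injectivity and the absence of crossings are expressed by countably many conditions, each involving finitely many coordinates. Each condition holds with probability tending to one, so all of them hold almost surely in the limit.

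By~\eqref{eq:identities}, $\pi_n^{-1}$ has the same law as $\pi_n$. The point $\pi_n(i_n)$ is uniform and independent of $\pi_n$. So, for each $m\in\Z$, the variables $\pi_n^{-1}(\pi_n(i_n)+m)-i_n$, which are defined with probability tending to one, are also tight. Hence the probability that $m\in\{\sigma(-D),\dots,\sigma(D)\}$ tends to one as $D\to\infty$. Thus $\sigma$ is almost surely surjective.
\end{proof}

\begin{remark}
We have not proved that the limit in Theorem~\ref{thm:local} is unique. The argument also gives no polynomial bound on the tail of the arc length, and no power saving for monotone subsequences. One obstacle is the factor $C^k$ in Lemma~\ref{lem:narrow}, which is the cost of closing a neck of width $k$.
\end{remark}

\end{document}
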